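\documentclass{amsart}
\usepackage{mathpazo}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{signconj}{Euler Characteristic Sign Conjecture}

\title{An Elementary Proof of the Euler Characteristic Inequality for Haken 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Edmonds proved that the Euler characteristic of a compact Haken 4-manifold is at least a certain number $\varphi$ computed from its boundary pattern, and hence is nonnegative when the manifold is closed. His argument rests on the Davis--Okun theorem about flag 3-spheres, which was proved using $\ell^2$-homology. We give a proof of the full inequality that uses only counting. In particular we derive the Davis--Okun inequality, in about a page, from Euler's formula for plane graphs.
\end{abstract}
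\maketitle

\section{Introduction}

This paper concerns a special case of a well-known question about aspherical manifolds.

\begin{signconj}
Every closed aspherical $2m$-manifold $X$ satisfies $(-1)^m\chi(X)\ge 0$.
\end{signconj}

The Haken manifolds of Foozwell and Rubinstein \cite{FR} are aspherical manifolds that fall apart into cells after finitely many cuts along hypersurfaces. For these, Edmonds \cite{E} settled the conjecture in dimension 4.

\begin{thm}\label{thm:closed}
A closed Haken 4-manifold has nonnegative Euler characteristic.
\end{thm}

This is the closed case of his main theorem, which allows a boundary divided into facets. Write $f_0(X)$ for the number of points that lie on four facets.

\begin{thm}\label{thm:main}
Every compact Haken 4-manifold $X$ satisfies
\[
\chi(X)\ \ge\ \varphi(X):=-\frac1{16}f_0(X)+\frac14\sum_{F}\chi(F),
\]
where $F$ runs over the facets of $X$.
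\end{thm}

The difficulty lies in the case of a single Haken 4-cell, where the inequality is the 3-dimensional case of the Charney--Davis conjecture \cite{CD}. Our contribution is a direct proof of that case, in the following form. Recall that a simplicial complex is \emph{flag} if every set of pairwise adjacent vertices spans a simplex.

\begin{thm}\label{thm:flag}
Let $L$ be a nonempty, finite, connected flag complex in which the link of each vertex is a triangulated 2-sphere. Then
\[
\kappa(L):=\sum_{s\in L}\left(-\frac12\right)^{|s|}\ \ge\ 0,
\]
where $s$ runs over all simplices, including the empty one, and $|s|$ is the number of vertices of $s$.
\end{thm}

For flag 3-spheres this is due to Davis and Okun \cite{DO}. They used the $\ell^2$-homology of right-angled Coxeter groups, together with Andreev's theorem and the $L^2$-cohomology of hyperbolic 3-space. Both Edmonds \cite{E} and Davis and Edmonds \cite{DE}, who streamlined the reduction to cells, quote this result. Okun and Schreve \cite{OS} applied $L^2$-methods directly to manifolds with hierarchies.

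There has been much recent progress. Avramidi, Okun and Schreve \cite{AOS} replaced the hyperbolic geometry in \cite{DO} by branched covers and Betti numbers over skew fields. Choi \cite{C} proved the Charney--Davis conjecture in all dimensions, using Hughes-free division rings and Steenrod's cup-$i$ products. A preprint of OpenAI \cite{O} announces the Singer conjecture in dimension 4, which implies Theorem \ref{thm:closed}. All of these works pass through $L^2$-Betti numbers or their analogues, and all prove more than a numerical inequality. We prove only the inequality. In exchange we need no groups, covering spaces or homological algebra, and we quote no result from any of these papers.

\subsection*{Outline}
Section \ref{sec:facts} recalls the definitions and Section \ref{sec:approach} explains the idea. In Section \ref{sec:results} we deduce Theorem \ref{thm:main} from Theorem \ref{thm:flag} and two routine propositions, which are proved in Sections \ref{sec:cut} and \ref{sec:cells}. Section \ref{sec:flag} contains the proof of Theorem \ref{thm:flag} and can be read on its own.

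\subsection*{Acknowledgement of sources}
The function $\varphi$ and the reduction to cells are due to Edmonds \cite{E}. Section \ref{sec:cut} condenses his computation, and the proof of flagness in Section \ref{sec:cells} follows \cite{DE}. Lemma \ref{lem:planar} is the numerical counterpart of a vanishing theorem for planar complexes in \cite{DO}, where decompositions along vertex stars are also a basic tool. Enlarging a subcomplex by vertices whose links meet it in non-simplices is a technique used in \cite{AOS} to prove vanishing of first $L^2$-Betti numbers for surface triangulations. There the subcomplexes at which the process stops are called \emph{sated}. The step that we believe to be new is Case 2 in the proof of Theorem \ref{thm:flag}, which continues past a sated subcomplex.

\section{Basic Facts about Haken Manifolds}\label{sec:facts}

We follow \cite{FR,E}, recording only what the proof needs.

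\subsection{Boundary patterns}
A (complete) \emph{boundary pattern} on a compact $n$-manifold $X$ is a finite family of compact connected $(n-1)$-manifolds, called \emph{facets}, with union $\partial X$, such that the intersection of any $k$ distinct facets is empty or an $(n-k)$-manifold. They meet like the walls of a manifold with corners. The components of the intersections are the \emph{faces} of $X$, and $f_0(X)$ is the number of $0$-faces. A facet $F$ inherits a boundary pattern, whose facets are the components of its intersections with the other facets of $X$.

\subsection{Haken cells}
A \emph{Haken 2-cell} is a polygon with at least four sides. For $n\ge3$, a \emph{Haken $n$-cell} is an $n$-cell with a \emph{useful} boundary pattern whose facets are Haken $(n-1)$-cells. For a cell, the definition of usefulness includes the following two conditions, which are the only ones we use.
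\begin{enumerate}
\item[(U1)] The intersection of two facets is empty or connected.
\item[(U2)] Three facets that meet pairwise have a common point.
\end{enumerate}

\subsection{Hierarchies}
Let $G\subset X$ be a compact, properly embedded, two-sided hypersurface transverse to all faces. Its facets are the components of the sets $F\cap G$, for $F$ a facet of $X$. Removing an open product neighborhood of $G$ gives the cut-open manifold $X|G$. Its facets are the components of the cut-open facets $F|(F\cap G)$ and of the two copies of $G$.

A \emph{Haken $n$-manifold} comes with a \emph{hierarchy}, a finite sequence of such cuts that ends in a disjoint union of Haken $n$-cells. The definition also asks that the hypersurfaces be essential and the intermediate patterns useful, but this will play no role.

\section{Approach to the Inequality}\label{sec:approach}

The difference $\chi-\varphi$ is unchanged by cutting, and on a Haken 4-cell it equals $\kappa(L)$ for a flag complex $L$. So everything depends on Theorem \ref{thm:flag}.

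To prove that theorem we start with the star of a vertex, where $\kappa=0$, and enlarge it to all of $L$ without ever decreasing $\kappa$. Euler's formula shows that we may add any vertex that has two nonadjacent neighbors in the part already built. When there is no such vertex, the part already built is so sparsely attached to the rest of $L$ that we may add an entire star instead.

\subsubsection*{Notation}
For a manifold $X$ with boundary pattern, let $\sigma(X)$ be the sum of the Euler characteristics of its facets. Thus $\varphi=-\frac1{16}f_0+\frac14\sigma$ in dimension 4. The \emph{nerve} $L(X)$ is the simplicial complex whose vertices are the facets of $X$ and whose simplices are the sets of facets with a common point.

\section{Results}\label{sec:results}

\begin{prop}\label{prop:cut}
Let $X$ be a compact 4-manifold with a boundary pattern, and let $Y=X|G$. Then $\chi(Y)-\varphi(Y)=\chi(X)-\varphi(X)$.
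\end{prop}

\begin{prop}\label{prop:cell}
If $X$ is a Haken 4-cell, then $L(X)$ satisfies the hypotheses of Theorem \ref{thm:flag}, and $\chi(X)-\varphi(X)=\kappa(L(X))$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:closed} from Theorem \ref{thm:flag} and the two propositions]
Let $X_1,\dots,X_r$ be the Haken 4-cells at the end of a hierarchy for $X$. Both $\chi$ and $\varphi$ are additive under disjoint union, so
\[
\chi(X)-\varphi(X)=\sum_{i=1}^r\bigl(\chi(X_i)-\varphi(X_i)\bigr)=\sum_{i=1}^r\kappa(L(X_i))\ge0 .
\]
If $X$ is closed, it has no facets and $\varphi(X)=0$.
\end{proof}

\section{The Transformation Law}\label{sec:cut}

\begin{proof}[Proof of Proposition \ref{prop:cut}]
Cutting a manifold along a two-sided hypersurface $H$ adds $\chi(H)$ to its Euler characteristic. Apply this to $X$ and to each of its facets. The $0$-faces of $Y$ are those of $X$ and two copies of those of $G$. Hence
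\begin{align*}
\chi(Y)&=\chi(X)+\chi(G),\\
\sigma(Y)&=\sigma(X)+\sigma(G)+2\chi(G),\\
f_0(Y)&=f_0(X)+2f_0(G).
\end{align*}

Next compute $\chi(\partial G)$ by inclusion--exclusion over the facets of $G$. The triple intersections consist of the $f_0(G)$ points that are $0$-faces. The double intersections are compact 1-manifolds with $3f_0(G)$ endpoints in all, so their Euler characteristics add up to $\frac32f_0(G)$. Since $G$ has odd dimension,
\[
2\chi(G)=\chi(\partial G)=\sigma(G)-\tfrac32f_0(G)+f_0(G)=\sigma(G)-\tfrac12f_0(G).
\]
Therefore
\[
\varphi(Y)-\varphi(X)=\tfrac14\bigl(\sigma(G)-\tfrac12f_0(G)\bigr)+\tfrac12\chi(G)=\chi(G)=\chi(Y)-\chi(X).\qedhere
\]
\end{proof}

\section{Evaluation on Haken 4-Cells}\label{sec:cells}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
Let $F$ be a facet of a Haken $n$-cell $X$, with $n\ge3$. By (U1), the map $F'\mapsto F\cap F'$ is a bijection from the other facets that meet $F$ to the facets of $F$. It identifies the link of $F$ in $L(X)$ with $L(F)$.

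We claim that for all $n\ge2$ the nerve of a Haken $n$-cell is flag, and that $n$ distinct facets have at most one common point. Both claims hold for polygons with at least four sides. Let $n\ge3$, and suppose that the distinct facets $F,F_1,\dots,F_k$ meet pairwise. By (U2) the facets $F\cap F_i$ of $F$ meet pairwise. By induction they have a common point, and it is unique if $k=n-1$. This proves both claims.

The facets of a Haken 3-cell are thus polygons tiling a 2-sphere, three at each corner, with any two sharing at most one side and any three at most one point. Its nerve is the dual triangulation of that sphere. So if $X$ is a Haken 4-cell, then $L=L(X)$ is a flag complex whose vertex links are 2-spheres. It is connected because the facets are closed sets covering the connected space $\partial X$.

Let $L$ have $a$ vertices, $b$ edges, $c$ triangles and $d$ tetrahedra. Then $d=f_0(X)$, and $a=\sigma(X)$ because the facets are cells. Each triangle lies in two tetrahedra, so $c=2d$. A 2-sphere with $p$ vertices has $2p-4$ triangles, and summing this over the vertex links gives $4d=4b-4a$. Hence
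\[
\kappa(L)=1-\frac a2+\frac{a+d}4-\frac{2d}8+\frac d{16}=1-\frac a4+\frac d{16}=\chi(X)-\varphi(X).\qedhere
\]
\end{proof}

\section{The Charney--Davis Quantity}\label{sec:flag}

Let $L$ be as in Theorem \ref{thm:flag}, with vertex set $V$. A \emph{clique} is a possibly empty set of pairwise adjacent vertices. Since $L$ is flag, the cliques are exactly the simplices. Let $N(v)$ be the set of neighbors of a vertex $v$. The cliques in $N(v)$ are the simplices of the link of $v$, so they have at most three vertices.

For $A\subseteq V$ put
\[
\kappa(A)=\sum_{\text{cliques }s\subseteq A}\left(-\frac12\right)^{|s|}.
\]
We must show that $\kappa(V)\ge0$. Sorting cliques by whether they contain $v$ gives
\begin{equation}\label{eq:vertex}
\kappa(A\cup\{v\})=\kappa(A)-\tfrac12\kappa(A\cap N(v))\qquad\text{for }v\notin A.
\end{equation}
In particular $\kappa(A\cup\{v\})=\frac12\kappa(A)$ when $A\subseteq N(v)$, and a clique with $k$ vertices has $\kappa=2^{-k}$. If no edge joins $A\setminus B$ to $B\setminus A$, then each clique in $A\cup B$ lies in $A$ or in $B$, so
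\begin{equation}\label{eq:union}
\kappa(A\cup B)=\kappa(A)+\kappa(B)-\kappa(A\cap B).
\end{equation}

\subsection{Subsets of a link}

\begin{lemma}\label{lem:planar}
For every vertex $v$ we have $\kappa(N(v))=0$, and $\kappa(A)\le0$ for every $A\subseteq N(v)$ that is not a clique.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph induced on $A$. It is drawn in the 2-sphere $S$ that is the link of $v$.

Suppose first that $\Gamma$ is connected. Let it have $p$ vertices, $q$ edges and $t$ cliques of size three. Note that $p\ge3$, as $A$ is not a clique. The $t$ cliques span triangles of $S$, whose interiors are regions of $S\setminus\Gamma$. Let $h$ be the number of other regions.

Each of these other regions has a boundary walk of length at least $4$. Otherwise it would be bounded by a 3-cycle. That cycle spans a triangle of $S$, and the region would be the whole complement of this triangle, which would make $A$ a clique. Counting sides of edges now gives $2q\ge3t+4h$. By Euler's formula $p-q+t+h=2$,
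\[
8\kappa(A)=8-4p+2q-t=3t+4h-2q\le0 .
\]
When $A=N(v)$ we have $h=0$ and $2q=3t$, so equality holds.

Suppose now that $\Gamma$ has $m\ge2$ components. Each is a nonempty clique or is covered by the first case, so each has $\kappa\le\frac12$. Since $\kappa(\emptyset)=1$, formula \eqref{eq:union} gives $\kappa(A)\le\frac m2-(m-1)\le0$.
\end{proof}

\subsection{Adding vertices and stars}

Call a set $A\subseteq V$ \emph{thick} if every vertex of $A$ has two nonadjacent neighbors in $A$. A union of thick sets is thick.

\begin{lemma}\label{lem:star}
For every vertex $v$, the set $B_v=N(v)\cup\{v\}$ is thick and $\kappa(B_v)=0$.
\end{lemma}

\begin{proof}
We have $\kappa(B_v)=\frac12\kappa(N(v))=0$. Given $w\in N(v)$, choose an edge $wx$ of the link of $v$. It lies in two triangles $wxy$ and $wxy'$ of the link. The vertices $y$ and $y'$ are not adjacent, because $N(v)$ contains no clique of size four. They are neighbors of both $w$ and $v$.
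\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
By Lemma \ref{lem:star} there is a nonempty thick set $A$ with $\kappa(A)\ge0$. Choose a largest one, and suppose that $A\ne V$.

\smallskip
\emph{Case 1: for some $v\notin A$, the set $A\cap N(v)$ is not a clique.}
Then $A\cup\{v\}$ is thick. By \eqref{eq:vertex} and Lemma \ref{lem:planar},
\[
\kappa(A\cup\{v\})=\kappa(A)-\tfrac12\kappa(A\cap N(v))\ge\kappa(A).
\]
This contradicts the choice of $A$.

\smallskip
\emph{Case 2: for every $w\notin A$, the set $A\cap N(w)$ is a clique.}
As $L$ is connected, some $v\in A$ has a neighbor outside $A$. Then $A\cup B_v$ is thick and strictly larger than $A$.

If $w\in B_v\setminus A$, then $A\cap N(w)$ is a clique containing $v$, and so it lies in $B_v$. Thus no edge joins $B_v\setminus A$ to $A\setminus B_v$, and \eqref{eq:union} applies. We have $\kappa(B_v)=0$ and $A\cap B_v=(A\cap N(v))\cup\{v\}$, so
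\[
\kappa(A\cup B_v)=\kappa(A)-\kappa(A\cap B_v)=\kappa(A)-\tfrac12\kappa(A\cap N(v)).
\]
Since $A$ is thick, $A\cap N(v)$ is not a clique. Lemma \ref{lem:planar} gives $\kappa(A\cup B_v)\ge\kappa(A)$, again a contradiction.

\smallskip
Hence $A=V$, and $\kappa(L)=\kappa(V)\ge0$.
\end{proof}

\section{Concluding Discussion}

The proof uses nothing about the global topology of $L$ except that it is connected. In the notation of Section \ref{sec:cells} we have $16\kappa(L)=b-5a+16$. So Theorem \ref{thm:flag} says that a flag triangulation of any closed connected 3-manifold with $a$ vertices has at least $5a-16$ edges.

The restriction on the dimension enters through Lemma \ref{lem:planar}, whose analogue for flag 4-spheres is false. If $C_5$ is the pentagon, then the flag 4-sphere $S^0*C_5*C_5$ has the induced subcomplexes $C_5$ and $C_5*C_5$, with $\kappa=-\frac14$ and $\kappa=\frac1{16}$ respectively. A counting proof of the higher-dimensional inequalities of \cite{C} would therefore need a further idea.

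\end{document}
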